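\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\newcommand{\VV}{\mathscr V}\newcommand{\QQ}{\mathscr Q}
\newcommand{\PP}{\mathscr P}\newcommand{\TT}{\mathscr T}
\newcommand{\fa}{\mathfrak a}\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}\newcommand{\Dom}{\mathsf D}
\newcommand{\lb}{\langle}\newcommand{\rb}{\rangle}
\newcommand{\ud}{\,{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title[The Kato estimate on arbitrary open sets]{The Kato square root estimate for magnetic Schr\"odinger operators on arbitrary open sets}
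\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subseteq\R^d$ be open, let $A\in L^2_{\rm loc}(\Omega;\R^d)$ and $0\le V\in L^1_{\rm loc}(\Omega)$, and consider $Du=(\nabla u-iAu,\,V^{1/2}u)$ with Dirichlet boundary conditions. We prove that
$$\|\sqrt{D^*BD}\,u\|_2\eqsim\|Du\|_2$$
for every bounded measurable complex matrix $B$ satisfying G\aa rding's inequality. Nothing more is assumed about $\Omega$, $A$ and $V$, and the constants do not depend on them. In particular, this solves the Kato square root problem for elliptic systems with Dirichlet conditions on every open set. It also applies to rough perturbations of harmonic oscillators, twisted Laplacians and Witten Laplacians. The main tool is a local $T(b)$ theorem in which the constant functions are replaced by an arbitrary finite-dimensional space.
\end{abstract}

\maketitle

\section{Introduction}

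In the early 1960's, Kato \cite{Kato} and Lions \cite{Lions} asked when the square root of the operator associated with a closed sectorial form has the same domain as the form. McIntosh \cite{McI72} showed that this can fail. For divergence form operators on $\R^d$ with bounded measurable complex coefficients it was proved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}, and for systems in \cite{AHMT}. Axelsson, Keith and McIntosh \cite{AKM1} then placed this theorem in a perturbation theory for the $H^\infty$-calculus of Dirac operators. In their work on Weyl pairs, van Neerven and Portal \cite{NP} propose to develop a similar ``rough'' theory in which the partial derivatives are replaced by position and momentum operators.

In this paper we prove the square root estimate for such operators, and for a much larger class. On an open set $\Omega\subseteq\R^d$ we consider
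$$Du=(\nabla u-iAu,\ V^{1/2}u),\qquad A\in L^2_{\rm loc}(\Omega;\R^d),\quad 0\le V\in L^1_{\rm loc}(\Omega),$$
with Dirichlet boundary conditions. The momenta $\frac1i\partial_j-A_j$ satisfy the canonical commutation relations with the position operators, but their commutators with each other are unrestricted. Our main result, Theorem \ref{thm:main}, states that for $L=D^*BD$ with bounded measurable elliptic $B$,
\begin{equation}\label{eq:kato}
\Dom(\sqrt L)=\Dom(D),\qquad \|\sqrt L\,u\|\eqsim\|Du\|,
\end{equation}
with constants independent of $\Omega$, $A$ and $V$.

To our knowledge, this is new even when only one of the three data is non-trivial. For $A=0$ and $V=0$, it is the square root problem with Dirichlet conditions. It was solved for all open sets when $d=1$ in \cite{AT92}. In higher dimensions it was solved for Lipschitz domains in \cite{AT03,AKM2}, and under progressively weaker hypotheses in \cite{EHT,BEH}. The last three papers also treat mixed boundary conditions, and \cite{BEH} still requires the Dirichlet boundary to be Ahlfors--David regular. For $\Omega=\R^d$ and $A=0$, the estimate is known for potentials that are small in a suitable sense \cite{GHN}, that satisfy a regularity estimate for $(V-\Delta)^{\alpha/2}$ with some $\alpha>1$ \cite{Bai}, or that belong to a reverse H\"older class \cite{MT}. Covariant derivatives are treated in \cite{BM} under bounded geometry assumptions.

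Hypotheses of this kind serve to approximate $Du$ by constants on small cubes, after $u$ has been smoothed with the resolvent of $H=D^*D$. This is impossible in general. The energy of an $H$-harmonic function may concentrate on a set of arbitrarily small measure, for instance around many tiny holes in $\Omega$. We therefore replace the constants by the gradients of a $(d+1)$-dimensional space of $H$-harmonic functions.

In Section \ref{sec:main} we reduce \eqref{eq:kato} to an estimate for local approximation by $L$-harmonic functions, analogous to Dorronsoro's theorem \cite{Dor} on approximation by affine functions. As in \cite{AHLMT}, this will be proved by testing on solutions. The local $T(b)$ theorem we need is proved in Section \ref{sec:Tb}. It holds for an arbitrary finite-dimensional space of functions and uses no stopping times. The device of inserting a parameter in a Bellman function, and then removing it by an estimate for polynomials of bounded degree, is taken from the matrix-weighted Carleson embedding theorem of Culiuc and Treil \cite{CT}. We apply it to the value function of the $T(b)$ testing problem.

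In Section \ref{sec:flat} we divide the cubes into two classes. On \emph{flat} cubes, $D$ is close to the ordinary gradient in a suitable gauge, and an iteration in the style of Avellaneda and Lin \cite{AL} produces the required space of harmonic functions. The remaining cubes obey a Hardy inequality. In Section \ref{sec:proof} we combine these facts, using random dyadic grids as introduced by Nazarov, Treil and Volberg \cite{NTV}. The only substantial result we quote is McIntosh's quadratic estimate for accretive operators. In particular, the solution of the Kato problem on $\R^d$ is not used.

\medskip
{\em Notation and conventions.} Functions on $\Omega$ are extended by zero. We write $\|\cdot\|$ and $\lb\cdot,\cdot\rb$ for the norm and inner product of $L^2(\R^d)$, and $\|\cdot\|_S$ for the norm of $L^2(S)$. Cubes have sides parallel to the axes, and $rQ$ is the open cube concentric with $Q$ and $r$ times as large. Constants implied by $\lesssim$ and $\eqsim$ depend only on $d$ and on the parameters $m,\lambda,\Lambda$ introduced below. Our class of operators is invariant under dilations, which we use to normalise side lengths.

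\section{Preliminaries}

\subsection{The operator $D$}
Fix $\Omega$, $A$ and $V$ as above and write $\nabla_Au=\nabla u-iAu$. The operator $Du=(\nabla_Au,V^{1/2}u)$ is closable on $C_{\rm c}^\infty(\Omega)$. We denote its closure again by $D$, and its domain, with the graph norm, by $\VV$. By mollification, $\VV$ contains the space ${\rm Lip}_{\rm c}(\Omega)$ of compactly supported Lipschitz functions. For $u,v\in\VV$ and a bounded Lipschitz function $\varphi$ on $\R^d$ we have
\begin{align}
\varphi u&\in\VV,& D(\varphi u)&=\varphi Du+(u\nabla\varphi,0),\label{eq:leib}\\
u\bar v&\in W^{1,1}(\R^d),& \nabla(u\bar v)&=\bar v\,\nabla_Au+u\,\overline{\nabla_Av},\label{eq:prod}\\
|u|&\in W^{1,2}(\R^d),& |\nabla|u||&\le|Du|.\label{eq:dia}
\end{align}
These are immediate for test functions and extend by density. On $\C^m$-valued functions, $D$ acts componentwise, and we keep the notation $\VV$.

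\subsection{Harmonic functions}
Let $B$ be a measurable function on $\Omega$ with values in the complex square matrices of size $m(d+1)$, and put $\fa(u,v)=\lb BDu,Dv\rb$. We assume that, for some $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:ell}
\|B\|_\infty\le\Lambda,\qquad \Re\fa(u,u)\ge\lambda\|Du\|^2\quad(u\in\VV).
\end{equation}
Then $\fa$ is a closed sectorial form. Let $L=D^*BD$ be the associated maximal accretive operator on $L^2(\Omega;\C^m)$, and let $H=D^*D$.

For a bounded open set $O\subseteq\R^d$, not necessarily contained in $\Omega$, let $\VV(O)$ be the closure in $\VV$ of the elements with compact support in $O$. We call $h\in\VV$ \emph{$L$-harmonic in $O$} if $\fa(h,\psi)=0$ for all $\psi\in\VV(O)$. The case $B=I$ defines $H$-harmonic functions.

\begin{lemma}\label{lem:basic}
Let $O$ be bounded and open, and let $u\in\VV$.
\begin{enumerate}
\item If $u\in\VV(O)$, then $\|u\|\le{\rm diam}(O)\|Du\|$.
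\item There is a unique $h\in u+\VV(O)$ which is $L$-harmonic in $O$, and $\|D(u-h)\|\lesssim\|Du\|_O$. We call it the $L$-harmonic replacement of $u$ in $O$.
\item Suppose that $f\in L^2(O)$ and $\fa(u,\psi)=\lb f,\psi\rb$ for all $\psi\in\VV(O)$. If $O'\subseteq O$ has distance at least $r$ from $\partial O$, then $\|Du\|_{O'}\lesssim r^{-1}\|u\|_O+r\|f\|_O$.
\item If in (3) we have $m=1$ and $B=I$, then $\Delta|u|^2=2|Du|^2-2\Re(f\bar u)$ in $O$, in the sense of distributions.
\item If $u\in\Dom(H)$ and $\chi\in C_{\rm c}^\infty(\R^d)$, then $\chi u\in\Dom(H)$ and $H(\chi u)=\chi Hu-2\nabla\chi\cdot\nabla_Au-u\Delta\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Friedrichs' inequality for $|u|$, and (2) follows from (1) and the Lax--Milgram lemma. For (3), take a real cutoff $\varphi$ supported in $O$, with $\varphi=1$ near $O'$, $|\varphi|\le1$ and $|\nabla\varphi|\lesssim r^{-1}$. With $X=(u\nabla\varphi,0)$, the rule \eqref{eq:leib} gives
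$$\fa(\varphi u,\varphi u)=\lb f,\varphi^2u\rb+\lb BX,D(\varphi u)\rb-\lb B(D(\varphi u)-X),X\rb.$$
Now use \eqref{eq:ell} and Young's inequality. For (4), test the equation with $\varphi u$, where $\varphi\in C_{\rm c}^\infty(O)$ is real, take real parts, and use \eqref{eq:prod}. Part (5) follows by expanding $\lb D(\chi u),D\psi\rb$ with \eqref{eq:leib} and \eqref{eq:prod}.
\end{proof}

\subsection{Scales}
Let $\theta\le2^{-7}$ be a power of $2$. It depends only on $d$ and will be fixed in Lemma \ref{lem:flat}. For $j\in\Z$ let $t_j=\theta^j$, let $\QQ_j$ be the set of dyadic cubes of side $t_j$, and put $\QQ=\bigcup_j\QQ_j$. The \emph{children} of $Q\in\QQ_j$ are its $\theta^{-d}$ subcubes in $\QQ_{j+1}$. We write $Q^*=100Q$. If $Q'$ is a child of $Q$, then $Q'^*\subseteq2Q$ and $3Q'^*\subseteq Q^*$.

With $u\in\VV$ we associate the functions
$$U_j=(1+t_j^2H)^{-1}u,\qquad \rho_j=t_j^{-1}(u-U_j)=t_jHU_j,\qquad u_j=U_j-U_{j-1},$$
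and $\alpha_j=|\rho_j|+|\rho_{j-1}|+|Du_j|$. By the spectral theorem, $u=U_j+\sum_{k\ge1}u_{j+k}$ in $\VV$ and $\sum_j\|\rho_j\|^2\lesssim\|Du\|^2$. Since $\|Du_j\|^2=\lb Hu_j,u_j\rb$, it follows that
\begin{equation}\label{eq:LP}
t_j^{-1}|u_j|+|Du_j|+t_j|Hu_j|\lesssim\alpha_j,\qquad\sum_{j\in\Z}\|\alpha_j\|^2\lesssim\|Du\|^2.
\end{equation}
By the Cauchy--Schwarz inequality and bounded overlap, we also have
\begin{equation}\label{eq:tail}
\sum_{Q\in\QQ}\gamma_Q^2\lesssim\|Du\|^2,\quad\text{where}\quad\gamma_Q=\sum_{k\ge0}\theta^{k/4}\|\alpha_{j+k}\|_{3Q^*}\quad(Q\in\QQ_j).
\end{equation}

\section{The square root estimate}\label{sec:main}

\begin{theorem}[Square root estimate]\label{thm:main}
Let $\Omega\subseteq\R^d$ be open, $A\in L^2_{\rm loc}(\Omega;\R^d)$ and $0\le V\in L^1_{\rm loc}(\Omega)$. If $B$ satisfies \eqref{eq:ell}, then $\Dom(\sqrt L)=\VV$ and
$$C^{-1}\|Du\|\le\|\sqrt L\,u\|\le C\|Du\|\qquad(u\in\VV),$$
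where $C$ depends only on $d$, $m$, $\lambda$ and $\Lambda$.
\end{theorem}

In the following examples, $B_0$ is a bounded measurable matrix function of the appropriate size with $\Re B_0\ge\lambda$.

\begin{example}[Weyl pairs]
Let $Z=(\frac1i\partial_1,\dots,\frac1i\partial_d,x_1,\dots,x_d)$ be the standard pair. With $A=0$ and $V=|x|^2$ we have $Zu=SDu$, where each $S(x)$ is an isometry. Taking $B=S^*B_0S$ gives $\|\sqrt{Z^*B_0Z}\,u\|\eqsim\|Zu\|$. The same holds for the Weyl pair on $\R^{2d}$ which generates twisted convolutions in \cite{NP}. It corresponds to $A(x,\xi)=\frac12(-\xi,x)$ and $V=0$.
\end{example}

\begin{example}[Witten Laplacians]
Let $\phi\in C^2(\Omega)$ be real, with $\Delta\phi\le c|\nabla\phi|^2+C$ for some $c<1$. Let $\nabla^\phi$ be the closure of $u\mapsto\nabla u+u\nabla\phi$ on $C_{\rm c}^\infty(\Omega)$, and take $A=0$ and $V=1+|\nabla\phi|^2$. For test functions,
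$$\|\nabla^\phi u\|^2=\|\nabla u\|^2+\int(|\nabla\phi|^2-\Delta\phi)|u|^2.$$
Hence $\lb B_0\nabla^\phi u,\nabla^\phi v\rb+\lb u,v\rb=\lb BDu,Dv\rb$ for a matrix $B$ satisfying \eqref{eq:ell} with suitable constants. Substituting $u=e^{-\phi}f$, we find that the square root of $\nabla^*B_0\nabla$ on $L^2(\Omega,e^{-2\phi}\ud x)$ has domain $W^{1,2}_0(\Omega,e^{-2\phi}\ud x)$. The case $\phi=\frac12|x|^2$ gives Ornstein--Uhlenbeck operators with rough coefficients.
\end{example}

\begin{example}[Complex potentials]
If $W\in L^1_{\rm loc}(\Omega)$ and $\Re W\ge\lambda|W|$, the theorem applies to $-{\rm div}\,B_0\nabla+W$. Take $V=|W|$ and $B={\rm diag}(B_0,W/|W|)$.
\end{example}

\begin{example}[Mixed boundary conditions]
Let $F$ be any closed subset of $\partial\R^d_+$. Consider $-{\rm div}\,B_0\nabla$ on $\R^d_+$, with Dirichlet conditions on $F$ and Neumann conditions elsewhere. After reflecting the coefficients, this is the restriction to even functions of a Dirichlet operator on $\R^d\setminus F$. It therefore satisfies the square root estimate.
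\end{example}

\begin{corollary}[Perturbation]
If $B$ and $B'$ satisfy \eqref{eq:ell}, then
$$\|\sqrt{D^*BD}\,u-\sqrt{D^*B'D}\,u\|\lesssim\|B-B'\|_\infty\|Du\|\qquad(u\in\VV).$$
\end{corollary}

\begin{proof}
We may assume that $0<\delta:=\|B-B'\|_\infty\le\lambda/4$. For $|z|<\lambda/2\delta$, the theorem applies uniformly to $L_z=D^*(B+z(B'-B))D$. The functions $z\mapsto\sqrt{L_z}(1+sL_z)^{-1}u$ are holomorphic, being Dunford integrals of holomorphic resolvents. They are bounded by $C\|Du\|$ and converge to $\sqrt{L_z}\,u$ as $s\downarrow0$. The limit is therefore holomorphic, and the Schwarz lemma gives the result.
\end{proof}

We deduce Theorem \ref{thm:main} from a local statement. For $Q\in\QQ_j$ and $u\in\VV$ let
$$\beta_Q(u)=t_j^{-1}\inf\big\{\|u-h\|_{3Q}:\ h\text{ is $L$-harmonic in }3Q\big\}.$$
This is a Hilbertian seminorm. Taking $h=0$, and using Lemma \ref{lem:basic}(1),(2), we obtain
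\begin{equation}\label{eq:beta}
\beta_Q(u)\le t_j^{-1}\|u\|_{3Q},\qquad\beta_Q(u)\lesssim\|Du\|_{3Q}.
\end{equation}

\begin{theorem}[Harmonic approximation]\label{thm:beta}
For all $u\in\VV$,
$$\sum_{Q\in\QQ}\beta_Q(u)^2\lesssim\|Du\|^2.$$
\end{theorem}

The proof of this theorem occupies Sections \ref{sec:Tb}--\ref{sec:proof}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $u\in\VV$ and $t=t_j$. For $Q\in\QQ_j$ choose numbers $b_Q>\beta_Q(u)$ with $b^2:=\sum_Qb_Q^2<\infty$. Choose $h_Q$, $L$-harmonic in $3Q$, with $\|u-h_Q\|_{3Q}\le tb_Q$. Let $(\varphi_Q)$ be a smooth partition of unity subordinate to the cubes $2Q$, with $|\nabla\varphi_Q|\lesssim t^{-1}$. By Lemma \ref{lem:basic}(3), the series $g=\sum_Q\varphi_Qh_Q$ converges in $\VV$. Clearly $\|u-g\|\lesssim tb$.

On $2Q$ we have $g-h_Q=\sum_{Q'}\varphi_{Q'}(h_{Q'}-h_Q)$, where $Q'$ runs over $Q$ and its neighbours. Applying Lemma \ref{lem:basic}(3) to $h_{Q'}-h_Q$ in $3Q\cap3Q'$ gives $\|D(g-h_Q)\|_{2Q}\lesssim\sum_{Q'}b_{Q'}$. Therefore
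$$|\fa(g,\psi)|=\Big|\sum_Q\fa(g-h_Q,\varphi_Q\psi)\Big|\lesssim b\,(\|D\psi\|+t^{-1}\|\psi\|)\qquad(\psi\in\VV).$$
The function $f=g-(1+t^2L)^{-1}g$ satisfies $\|f\|^2+t^2\fa(f,f)=t^2\fa(g,f)$, so $\|f\|\lesssim tb$. Since $(1+t^2L)^{-1}$ is a contraction, we conclude that
$$\|t_jL(1+t_j^2L)^{-1}u\|^2=t_j^{-2}\|u-(1+t_j^2L)^{-1}u\|^2\lesssim\sum_{Q\in\QQ_j}\beta_Q(u)^2.$$

McIntosh's theorem (\cite{McI86}; see also \cite[Chapter 7]{Haase}) gives, for every maximal accretive operator $L$ on a Hilbert space and every $u\in\Dom(L)$,
$$\|\sqrt L\,u\|^2\eqsim\int_0^\infty\|tL(1+t^2L)^{-1}u\|^2\,\frac{{\rm d}t}t,$$
with absolute constants. The operators $(1+t_j^2L)(1+t^2L)^{-1}$ are uniformly bounded for $t_{j+1}\le t\le t_j$. Theorem \ref{thm:beta} thus yields $\|\sqrt L\,u\|\lesssim\|Du\|$ on $\Dom(L)$. Since $\Dom(L)$ is dense in $\VV$, we have $\VV\subseteq\Dom(\sqrt L)$ with the same estimate. This also applies to $L^*=D^*B^*D$. Hence, for $u\in\Dom(L)$,
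$$\lambda\|Du\|^2\le|\lb\sqrt L\,u,\sqrt{L^*}\,u\rb|\lesssim\|\sqrt L\,u\|\,\|Du\|.$$
As $\Dom(L)$ is a core for $\sqrt L$, the reverse inclusion and estimate follow.
\end{proof}

\section{A local $T(b)$ theorem}\label{sec:Tb}

In this section $\mathscr E$ is an arbitrary subspace of $L^2(\R^d;\C^N)$ of dimension at most $n$. For a cube $I$, let $\Pi_I$ be the orthogonal projection onto $E_I=\{\one_Ie:e\in\mathscr E\}$.

\begin{theorem}[Local $T(b)$]\label{thm:Tb}
Let $I$ range over the dyadic subcubes of a cube $I_0$. Let $\Theta_I\ge0$ be operators on $E_I$, all but finitely many of them zero, and write $\Theta_I[f]=\lb\Theta_I\Pi_If,\Pi_If\rb$. Let $K\ge1$. Suppose that for every $I$ and every $e\in E_I$ there is $g\in L^2(I;\C^N)$ such that
\begin{equation}\label{eq:test}
\Pi_Ig=e,\qquad\|g\|^2+\sum_{I'\subseteq I}\Theta_{I'}[g]\le K\|e\|^2.
\end{equation}
Then $\sum_I\Theta_I[f]\le C_nK^{2n}\|f\|_{I_0}^2$ for all $f$, where $C_n$ depends only on $n$.
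\end{theorem}

\begin{proof}
Define a self-adjoint operator $M_I$ on $E_I$ by
$$\lb M_Ie,e\rb=\min\Big\{\|g\|^2+\sum_{I'\subseteq I}\Theta_{I'}[g]:\ g\in L^2(I;\C^N),\ \Pi_Ig=e\Big\},$$
and let $\widetilde M_I=M_I-\Theta_I$. Then $1\le\widetilde M_I\le M_I\le K$. The inverses $N_I$ and $\widetilde N_I$ of $M_I$ and $\widetilde M_I$ therefore satisfy
\begin{equation}\label{eq:N}
K^{-1}\le N_I\le\widetilde N_I\le1.
\end{equation}
Let $J$ range over the $2^d$ dyadic children of $I$. Since $E_I\subseteq\bigoplus_JE_J$, minimising first over each $J$ gives
$$\lb\widetilde M_Ie,e\rb=\min\Big\{\sum_J\lb M_Je_J,e_J\rb:\ e_J\in E_J,\ \Pi_I\sum_Je_J=e\Big\}.$$
By Lagrange multipliers, the minimiser is $e_J=N_J\one_Jy$ for some $y\in E_I$, and the minimum equals $\lb y,e\rb$. Thus $\widetilde N_I$ is the compression of $\bigoplus_JN_J$ to $E_I$:
\begin{equation}\label{eq:comp}
\lb\widetilde N_Iy,y\rb=\sum_J\lb N_J\one_Jy,\one_Jy\rb\qquad(y\in E_I).
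\end{equation}

Fix $f$, and consider the rational functions
$$\Phi_I(z)=\lb(z-N_I)^{-1}\Pi_If,\Pi_If\rb,\qquad\widetilde\Phi_I(z)=\lb(z-\widetilde N_I)^{-1}\Pi_If,\Pi_If\rb,$$
and $F_I=\widetilde\Phi_I-\Phi_I$. Let $z\in[2,3]$. By \eqref{eq:N}, we have $F_I(z)\ge0$ and $0\le\Phi_I(z)\le\|f\|_I^2$. By \eqref{eq:comp},
$$\widetilde\Phi_I(z)=\max_{y\in E_I}\big(2\Re\lb f,y\rb-\lb(z-\widetilde N_I)y,y\rb\big)\le\sum_J\Phi_J(z).$$
Summing over the generations and telescoping, we obtain
\begin{equation}\label{eq:sumF}
\sum_IF_I(z)\le\|f\|_{I_0}^2\qquad(2\le z\le3).
\end{equation}

On the other hand,
$$F_I(0)=\lb(M_I-\widetilde M_I)\Pi_If,\Pi_If\rb=\Theta_I[f].$$
Let $q_I(z)=\det(z-N_I)\det(z-\widetilde N_I)$. Then $q_IF_I$ is a polynomial of degree at most $2n$. By \eqref{eq:N}, $|q_I(0)|\ge K^{-2n}$, and $|q_I|\le3^{2n}$ on $[2,3]$. All norms on the polynomials of degree at most $2n$ are equivalent, so
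$$\Theta_I[f]\le K^{2n}|q_I(0)F_I(0)|\le C_nK^{2n}\int_2^3F_I(z)\ud z.$$
Now sum over $I$ and use \eqref{eq:sumF}.
\end{proof}

The functions in $\mathscr E$ may concentrate near the boundary of a cube. The next lemma will show that this is harmless for most side lengths.

\begin{lemma}\label{lem:layer}
Fix a cube $S$. For cubes $I\supseteq S$, let $\tau(I)$ be the square of the Hilbert--Schmidt norm of the operator $\Pi_I\one_S$. Then $0\le\tau(I)\le n$, and for $S\subseteq I'\subseteq I$ we have the operator norm bound
$$\|\one_S\Pi_I\one_{I\setminus I'}\|^2\le\tau(I')-\tau(I).$$
\end{lemma}

\begin{proof}
The first assertion is clear. Let $f$ be supported in $S$, and let $e=\Pi_If$. Since $\one_{I'}e\in E_{I'}$,
$$\|\Pi_{I'}f\|^2\ge2\Re\lb f,\one_{I'}e\rb-\|\one_{I'}e\|^2=\|\Pi_If\|^2+\|\one_{I\setminus I'}\Pi_If\|^2.$$
Sum this over an orthonormal basis of $L^2(S;\C^N)$ and take adjoints.
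\end{proof}

\section{Flat cubes}\label{sec:flat}

This section does not involve $B$. We take $m=1$, and will later apply the results componentwise. Put $\eps=\theta^{d+6}$ and $[f]_Q=|Q^*|^{-1/2}\|f\|_{Q^*}$.

\begin{definition}
A cube $Q\in\QQ_j$ is \emph{flat} if there is $w\in{\rm Lip}_{\rm c}(\Omega)$ with $|w|\le1$ and
$$\frac1{|Q^*|}\int_{Q^*}\big(1-|w|^2+t_j^2|Dw|^2\big)\le\eps^2.$$
For each flat cube we fix such a function $w=w_Q$.
\end{definition}

\subsection{The cubes which are not flat}

\begin{proposition}[Hardy inequality]\label{prop:hardy}
For all $u\in\VV$,
$$\sum_{j\in\Z}\ \sum_{Q\in\QQ_j\ \rm not\ flat}t_j^{-2}\|u\|_{Q^*}^2\lesssim\|Du\|^2.$$
\end{proposition}

\begin{proof}
We first claim that if $Q\in\QQ_j$ is not flat, then
\begin{equation}\label{eq:poinc}
\|v\|_{Q^*}\lesssim t_j\|Dv\|_{Q^*}\qquad(v\in\VV).
\end{equation}
Suppose that $v\in C_{\rm c}^\infty(\Omega)$, $[v]_Q=1$ and $t_j[Dv]_Q\le\delta$, with $\delta$ small. By \eqref{eq:dia} and Poincar\'e's inequality, $[\,|v|-1]_Q\lesssim\delta$. So the set where $|v|<\frac12$ fills a proportion $\lesssim\delta^2$ of $Q^*$. The function $w=v/\max(|v|,\frac12)$ has modulus one off this set, and $|Dw|\le4|Dv|$. Thus $Q$ is flat if $\delta$ is a small multiple of $\eps$. This proves \eqref{eq:poinc}.

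Let $\kappa(x)=c\exp(-\sqrt{1+|x|^2})$ have integral one, and write $\kappa_s=s^{-d}\kappa(\cdot/s)$. For a parameter $\mu\ge1$ put
$$a_j=\kappa_{\mu t_j}*|u|,\qquad b_j=t_j^{-1}\big|a_j-|u|\big|+|\rho_j|.$$
Since $|1-\widehat\kappa(\xi)|\lesssim\min(1,|\xi|^2)$, Plancherel's theorem, \eqref{eq:dia} and \eqref{eq:LP} give $\sum_j\|b_j\|^2\lesssim\mu^2\|Du\|^2$. Since $|\nabla\kappa|+|\nabla^2\kappa|\lesssim\kappa$,
\begin{equation}\label{eq:harnack}
|\nabla a_j|\lesssim(\mu t_j)^{-1}a_j,\qquad|\Delta(a_j^2)|\lesssim(\mu t_j)^{-2}a_j^2.
\end{equation}

Let $Q\in\QQ_j$ be a cube which is not flat, and normalise so that $t_j=1$. Put $X=\|a_j\|_{2Q^*}$ and $Y=\|b_j\|_{2Q^*}$. We have $\big||U_j|-a_j\big|\le b_j$ and $|HU_j|\le b_j$. By \eqref{eq:harnack} and \eqref{eq:poinc},
$$X\lesssim\|a_j\|_{Q^*}\lesssim\|DU_j\|_{Q^*}+Y.$$
Take a standard cutoff $0\le\varphi\in C_{\rm c}^\infty(2Q^*)$ equal to $1$ on $Q^*$. By Lemma \ref{lem:basic}(4),
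\begin{align*}
\int\varphi|DU_j|^2&=\frac12\int\varphi\,\Delta(a_j^2)+\frac12\int(|U_j|^2-a_j^2)\Delta\varphi+\Re\int\varphi\,\overline{U_j}\,HU_j\\
&\lesssim\mu^{-2}X^2+XY+Y^2.
\end{align*}
Hence $X^2\lesssim\mu^{-2}X^2+XY+Y^2$, with a constant independent of $\mu$. Fixing $\mu$ large gives $X\lesssim Y$. Thus $t_j^{-1}\|u\|_{Q^*}\lesssim\|b_j\|_{2Q^*}$, and it remains to square and sum.
\end{proof}

\subsection{Harmonic functions on flat cubes}

Let $Q\in\QQ_j$ be flat, and let $\PP$ be a linear space of functions which are $H$-harmonic in $Q^*$. We say that $\PP$ is \emph{adapted to $Q$} if there is a linear map $a\mapsto p_a$ from the complex affine functions onto $\PP$ such that
$$[p_a-w_Qa]_Q\le\theta[a]_Q.$$
In particular, $\dim\PP\le d+1$. Given $\PP$, the \emph{excess} of $u$ on any cube $Q\in\QQ_j$ is
$$e_Q(u)=t_j^{-1}\min_{p\in\PP}\|u-p\|_{Q^*}.$$

\begin{lemma}\label{lem:flat}
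If $\theta$ is small enough, depending only on $d$, the following hold for every flat cube $Q$.
\begin{enumerate}
\item There is a space adapted to $Q$.
\item A space adapted to $Q$ is adapted to every flat child of $Q$.
\item If $\PP$ is adapted to $Q$ and $h$ is $H$-harmonic in $Q^*$, then $\sum_{Q'}e_{Q'}(h)^2\le\frac18e_Q(h)^2$, where the sum is over all children of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Q$ has side $1$. Write $w=w_Q$.(1) Let $p_a$ be the $H$-harmonic replacement of $wa$ in $Q^*$. For $\psi\in\VV(Q^*)$ we have $\int\nabla a\cdot\nabla(w\bar\psi)=0$. Hence, by \eqref{eq:leib} and \eqref{eq:prod},
$$\lb D(wa),D\psi\rb=\int a\,Dw\cdot\overline{D\psi}-\int\bar\psi\,\nabla a\cdot\nabla_Aw.$$
Taking $\psi=wa-p_a$ and using Lemma \ref{lem:basic}(1), we get $[p_a-wa]_Q\le C\eps[a]_Q\le\theta[a]_Q$. Here and in the rest of the proof, $C$ depends only on $d$, and not on $\theta$.

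We prepare (2) and (3) with an approximation estimate. Let $h$ be $H$-harmonic in $Q^*$. By Lemma \ref{lem:basic}(4), $|h|^2$ is subharmonic there. Together with Lemma \ref{lem:basic}(3), this gives
$$\|h\|_{L^\infty(4Q)}+\|Dh\|_{4Q}\le C[h]_Q.$$
Testing the equation with $\varphi w$, for $\varphi\in C_{\rm c}^\infty(Q^*)$, shows that ${\rm div}(\bar w\nabla_Ah)=Dh\cdot\overline{Dw}$. By \eqref{eq:prod}, the function $v=h\bar w$ therefore satisfies
$$\Delta v=Dh\cdot\overline{Dw}+{\rm div}(h\overline{\nabla_Aw})\quad\text{in }Q^*.$$
Let $\zeta$ be a smooth radial function with integral one, supported in the unit ball. By Newton's theorem, $\delta_0-\zeta=\Delta\Gamma$ for some $\Gamma\in W^{1,1}(\R^d)$ supported in the unit ball. Consequently, $v-\zeta*v=\Gamma*\Delta v$ has norm at most $C\eps[h]_Q$ in $L^1(2Q)$. Its norm in $L^\infty(2Q)$ is at most $C[h]_Q$. Since $h=wv+(1-|w|^2)h$, we obtain
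\begin{equation}\label{eq:moll}
\|h-w(\zeta*v)\|_{2Q}\le C\eps^{1/2}[h]_Q.
\end{equation}

Fix a child $Q'$. Let $Jh$ be the first-order Taylor polynomial of $\zeta*(h\bar w)$ at the centre of $Q'$. For every affine function $a$,
$$\zeta*(h\bar w)-a=\zeta*\big((h-wa)\bar w-(1-|w|^2)a\big).$$
This function and its first two derivatives are bounded on $2Q$ by $C([h-wa]_Q+\eps[a]_Q)$. Using \eqref{eq:moll} and $\theta^{-d/2}\eps^{1/2}=\theta^3$, we find that
\begin{align}
[Jh-a]_Q&\le C\big([h-wa]_Q+\eps[a]_Q\big),\label{eq:J1}\\
[h-wJh]_{Q'}&\le C\theta^2\big([h-wa]_Q+\eps[a]_Q\big)+C\theta^3[h]_Q.\label{eq:J2}
\end{align}
If $\PP$ is adapted to $Q$, then $[p_a]_Q\le2[a]_Q$, and \eqref{eq:J1} gives $[Jp_a-a]_Q\le\frac12[a]_Q$ for small $\theta$. In particular, $a\mapsto Jp_a$ is a bijection of the affine functions.

(2) Let $Q'$ be flat and put $w'=w_{Q'}$. Let $c$ be the mean of $w\overline{w'}$ over $Q'^*$. By \eqref{eq:prod} and Poincar\'e's inequality, $[w\overline{w'}-c]_{Q'}\le C\theta^{-d/2}\eps\le C\theta^3$. Also $[1-|w|^2]_{Q'}+[1-|w'|^2]_{Q'}\le C\theta^3$. Hence $\frac12\le|c|\le1$, and
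$$[w-cw']_{Q'}=\big[w(1-|w'|^2)+(w\overline{w'}-c)w'\big]_{Q'}\le C\theta^3.$$
Put $a'=cJp_a$. Since $a'$ is affine, $[a]_Q\le4[a']_Q\le C\theta^{-1}[a']_{Q'}$. By \eqref{eq:J2},
\begin{align*}
[p_a-w'a']_{Q'}&\le[p_a-wJp_a]_{Q'}+[w-cw']_{Q'}\sup_{Q'^*}|Jp_a|\\
&\le C\theta^3[a]_Q\le C\theta^2[a']_{Q'}\le\theta[a']_{Q'}.
\end{align*}
So the map $a'\mapsto p_a$ shows that $\PP$ is adapted to $Q'$.

(3) Subtracting an element of $\PP$, we may assume that $e_Q(h)=\|h\|_{Q^*}$. Given a child $Q'$, choose $a$ with $Jp_a=Jh$. Then $[p_a]_Q\le4[Jh]_Q\le C[h]_Q$ by \eqref{eq:J1}. Applying \eqref{eq:J2} to $h-p_a$ and the zero affine function gives $[h-p_a]_{Q'}\le C\theta^2[h]_Q$. Thus $e_{Q'}(h)^2\le C\theta^{d+2}e_Q(h)^2$, and there are $\theta^{-d}$ children.
\end{proof}

\section{Approximation by $L$-harmonic functions}\label{sec:proof}

A \emph{tree} is a finite family $\TT$ of flat cubes, with a largest element $R$ called its \emph{root}, such that the parent of every other member of $\TT$ belongs to $\TT$. We write $\TT_j=\TT\cap\QQ_j$.

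\begin{proposition}\label{prop:tree}
If $\TT$ is a tree with root $R\in\QQ_r$, then for all $u\in\VV$,
$$\sum_{Q\in\TT}\beta_Q(u)^2\lesssim\|Du\|^2+t_r^{-2}\|u\|^2.$$
\end{proposition}

\begin{proof}
We may assume that $r=0$. Choose a space adapted to $R$. By Lemma \ref{lem:flat}, it is adapted to every $Q\in\TT$. Let $\PP$ be the space of $\C^m$-valued functions whose components lie in it, and define $e_Q$ using $\PP$. We apply Section \ref{sec:Tb} with $\mathscr E=D\PP$ and $n=m(d+1)$. Since the elements of $\PP$ are $H$-harmonic in $R^*$,
\begin{equation}\label{eq:orth}
\Pi_ID\psi=0\quad\text{whenever $I\subseteq R^*$ and }\psi\in\VV(I).
\end{equation}

\smallskip\emph{Step 1. The excess is square summable.}
Let $Q\in\TT_j$, and let $h$ be the $H$-harmonic replacement of $U_j$ in $Q^*$. Then $\|D(U_j-h)\|^2=\lb HU_j,U_j-h\rb$. Lemma \ref{lem:basic}(1) therefore gives $\|u-h\|_{Q^*}\lesssim t_j\|\rho_j\|_{Q^*}$. By Lemma \ref{lem:flat}(3), summing over the children of $Q$,
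$$\sum_{Q'}e_{Q'}(u)^2\le\tfrac14e_Q(h)^2+C\|\rho_j\|_{Q^*}^2\le\tfrac12e_Q(u)^2+C'\|\rho_j\|_{Q^*}^2.$$
We sum this over the finite family $\TT$, and use $e_R(u)\le\|u\|$ and \eqref{eq:LP}, to obtain
\begin{equation}\label{eq:excess}
\sum_{Q\in\TT}e_Q(u)^2\lesssim\|Du\|^2+\|u\|^2.
\end{equation}

\smallskip\emph{Step 2. A random grid.}
Let $Q\in\TT_j$. For $c\in Q$ and $\frac12\le\sigma\le2$, let $I(c,\sigma)$ be the open cube with centre $c$ and side $8\sigma t_j$. Then $3Q\subseteq I(c,\sigma)\subseteq17Q$. Apply Lemma \ref{lem:layer} with $S=3Q$, and write $\tau(c,\sigma)=\tau(I(c,\sigma))$. This is a Borel function with values in $[0,n]$, non-increasing in $\sigma$. Hence, for $k\ge1$,
$$\int_1^2\big(\tau(c,\sigma-\theta^k)-\tau(c,\sigma)\big)\ud\sigma\le n\theta^k.$$
Since $\sum_{k\ge1}\theta^{k/2}\le\frac12$, Chebyshev's inequality shows that for each $c$, the set of $\sigma\in[1,2]$ satisfying
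\begin{equation}\label{eq:good}
\tau(c,\sigma-\theta^k)-\tau(c,\sigma)\le n\theta^{k/2}\quad\text{for all }k\ge1
\end{equation}
has measure at least $\frac12$.

Now choose $\sigma\in[1,2]$ and $y\in[0,1)^d$ uniformly and independently. Our grid consists of the dyadic subcubes of those cubes $8\sigma(y+l+[0,1)^d)$, $l\in\Z^d$, which meet $R$. We identify grid cubes with their interiors. They are all contained in $R^*$. Call $Q\in\TT_j$ \emph{good} if there is a grid cube $I_Q=I(c,\sigma)$, of side $8\sigma t_j$ and with centre $c\in Q$, for which \eqref{eq:good} holds. The cube $I_Q$ is then unique, and it determines $Q$. For fixed $\sigma$, the centres at this scale form a uniformly random translate of $8\sigma t_j\Z^d$. Hence each $Q\in\TT$ is good with probability at least $\frac12 16^{-d}$. It therefore suffices to prove, uniformly in the grid, that
\begin{equation}\label{eq:goal}
\sum_{Q\ \rm good}\beta_Q(u)^2\lesssim\|Du\|^2+\|u\|^2.
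\end{equation}

\smallskip\emph{Step 3. Reduction to $\PP$.}
For good $Q$, choose $s_Qu\in\PP$ with $\one_{I_Q}Ds_Qu=\Pi_{I_Q}Du$. By \eqref{eq:beta}, the choice does not affect any of the values of $\beta_Q$ below. We claim that, for all $u\in\VV$,
\begin{equation}\label{eq:state}
\sum_{Q\ \rm good}\beta_Q(u-s_Qu)^2\lesssim\|Du\|^2+\|u\|^2.
\end{equation}
Let $Q\in\TT_j$ be good, put $I=I_Q=I(c,\sigma)$, and let $p\in\PP$ attain $e_Q(u)$. Applying \eqref{eq:beta} to $u-p$ and to $s_Qu-p$ gives
$$\beta_Q(u-s_Qu)\lesssim e_Q(u)+\|\Pi_ID(u-p)\|_{3Q}.$$
Write $u-p=(U_j-p)+\sum_{k\ge1}u_{j+k}$. By Lemma \ref{lem:basic}(3) with $B=I$,
$$\|D(U_j-p)\|_{17Q}\lesssim t_j^{-1}\|U_j-p\|_{Q^*}+t_j\|HU_j\|_{Q^*}\lesssim e_Q(u)+\|\rho_j\|_{Q^*}.$$
For $k\ge1$, let $I'=I(c,\sigma-\theta^k)$. Choose a cutoff $\varphi\in C_{\rm c}^\infty(I)$ with $0\le\varphi\le1$, $\varphi=1$ on $I'$ and $|\nabla\varphi|\lesssim t_{j+k}^{-1}$. By \eqref{eq:orth},
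$$\Pi_IDu_{j+k}=\Pi_I\one_{I\setminus I'}D\big((1-\varphi)u_{j+k}\big).$$
Lemma \ref{lem:layer}, \eqref{eq:good} and \eqref{eq:LP} now give $\|\Pi_IDu_{j+k}\|_{3Q}\lesssim\theta^{k/4}\|\alpha_{j+k}\|_I$. Altogether, $\beta_Q(u-s_Qu)\lesssim e_Q(u)+\gamma_Q$. So \eqref{eq:state} follows from \eqref{eq:excess} and \eqref{eq:tail}.

\smallskip\emph{Step 4. The test functions.}
For $I=I_Q$ with $Q$ good, define $\Theta_I$ on $E_I$ by
$$\lb\Theta_Ie,e\rb=\beta_Q(p)^2,\qquad e=\one_IDp,\quad p\in\PP.$$
This is well defined by \eqref{eq:beta}, and $\Theta_I[Du]=\beta_Q(s_Qu)^2$. For all other grid cubes put $\Theta_I=0$.

We verify \eqref{eq:test}. Let $I$ be any grid cube, and let $e=\one_IDp$ with $p\in\PP$. Let $h=p+\psi$ be the $L$-harmonic replacement of $p$ in $I$, and put $g=\one_IDh$. By Lemma \ref{lem:basic}, $\|\psi\|\lesssim\|D\psi\|\lesssim\|e\|$. Hence $\|g\|\lesssim\|e\|$, and $\Pi_Ig=e$ by \eqref{eq:orth}. If $Q$ is good and $I_Q\subseteq I$, then $\beta_Q(h)=0$, and so
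$$\Theta_{I_Q}[g]=\beta_Q(p+s_Q\psi)^2=\beta_Q(\psi-s_Q\psi)^2.$$
By \eqref{eq:state} applied to $\psi$, the sum of these terms is $\lesssim\|e\|^2$. Thus \eqref{eq:test} holds with $K\lesssim1$.

Theorem \ref{thm:Tb}, applied in each maximal grid cube, gives $\sum_{Q\ \rm good}\beta_Q(s_Qu)^2\lesssim\|Du\|^2$. Together with \eqref{eq:state}, this proves \eqref{eq:goal}.
\end{proof}

It remains to sum over the trees. To do so, we replace $u$ on each tree by a function built only from the pieces of $u$ that belong to that tree.

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Fix integers $j_0<j_1$ and consider only the cubes in $\QQ_j$ with $j_0\le j\le j_1$. By \eqref{eq:beta} and Proposition \ref{prop:hardy}, those which are not flat contribute $\lesssim\|Du\|^2$. The flat ones split into disjoint trees, each of whose roots either lies in $\QQ_{j_0}$ or has a parent which is not flat.

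Let $\TT$ be one of these trees, with root $R\in\QQ_r$. Let $O_j=\bigcup_{Q\in\TT_j}2Q^*$. Choose $\chi_j\in C_{\rm c}^\infty(O_j)$ with $0\le\chi_j\le1$, equal to $1$ on $Q^*$ for each $Q\in\TT_j$, and with $t_j|\nabla\chi_j|+t_j^2|\Delta\chi_j|\lesssim1$. Define
$$u_\TT=\sum_{j=r}^{j_1}f_j,\qquad f_r=\chi_rU_r,\qquad f_j=\chi_ju_j\quad(j>r).$$
If $Q\in\TT_j$, then $\chi_i=1$ on $Q^*$ for $r\le i\le j$. So $u-u_\TT=\sum_{i>j}(1-\chi_i)u_i$ on $Q^*$, where $\chi_i=0$ if $\TT_i$ is empty. By \eqref{eq:beta} and \eqref{eq:LP},
\begin{equation}\label{eq:loc}
\beta_Q(u)\le\beta_Q(u_\TT)+C\gamma_Q.
\end{equation}

Put $\nu_j=t_j^{-1}\|f_j\|+t_j\|Hf_j\|$. By Lemma \ref{lem:basic}(5) and \eqref{eq:LP}, we have $\nu_j\lesssim\|\alpha_j\|_{O_j}$ for $j>r$. Using also Lemma \ref{lem:basic}(3), we have $\nu_r\lesssim t_r^{-1}\|u\|_{3R^*}+\|\rho_r\|_{3R^*}$. For $i\le j$,
$$|\lb Df_i,Df_j\rb|\le\|Hf_i\|\,\|f_j\|\le\theta^{j-i}\nu_i\nu_j.$$
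It follows that
$$\|Du_\TT\|^2+t_r^{-2}\|u_\TT\|^2\lesssim\sum_j\nu_j^2\lesssim t_r^{-2}\|u\|_{3R^*}^2+\sum_{Q\in\TT}\gamma_Q^2.$$
Applying Proposition \ref{prop:tree} to $u_\TT$ and using \eqref{eq:loc}, we obtain
$$\sum_{Q\in\TT}\beta_Q(u)^2\lesssim t_r^{-2}\|u\|_{3R^*}^2+\sum_{Q\in\TT}\gamma_Q^2.$$

We now sum over all the trees. The terms $\gamma_Q^2$ are controlled by \eqref{eq:tail}. If $R\notin\QQ_{j_0}$, then $3R^*\subseteq\widehat R^*$, where the parent $\widehat R$ is not flat. Each parent occurs at most $\theta^{-d}$ times, so these roots are controlled by Proposition \ref{prop:hardy}. The roots in $\QQ_{j_0}$ contribute $\lesssim t_{j_0}^{-2}\|u\|^2$. Therefore
$$\sum_{j=j_0}^{j_1}\sum_{Q\in\QQ_j}\beta_Q(u)^2\lesssim\|Du\|^2+t_{j_0}^{-2}\|u\|^2.$$
Letting $j_1\to\infty$ and $j_0\to-\infty$ completes the proof.
\end{proof}

\section{Open problems}

Theorem \ref{thm:main} gives the square root estimate for the rough theory proposed in \cite{NP}, but not a pseudo-differential calculus for the perturbed pairs considered there. The next step towards such a calculus would be its first-order version.
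\begin{enumerate}
\item[\rm(1)] To prove the quadratic estimates of \cite{AKM1} for arbitrary bounded accretive perturbations of $\bigl(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\bigr)$, with no further hypotheses on $\Omega$, $A$ and $V$.
\end{enumerate}
Theorem \ref{thm:Tb} requires no geometry. Section \ref{sec:flat}, on the other hand, uses extension by zero, and the fact that a single function $w_Q$ fixes the gauge. This suggests two further problems.
\begin{enumerate}
\item[\rm(2)] To decide whether the square root estimate holds with Neumann conditions on every open set.
\item[\rm(3)] To extend Theorem \ref{thm:main} to arbitrary Hermitian matrix-valued $A$ and $V\ge0$ of a fixed size.
\end{enumerate}

\end{document}
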